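\documentclass[12pt,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[top=3.5cm,left=3cm,right=3cm,bottom=3.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\diff}{\text{\normalfont d}}
\DeclareMathOperator{\Ang}{Ang}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\wri}{wr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{Foliated Cycles of Topological Laminations}
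\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a diffuse foliated cycle of real codimension two has a cohomology class of square zero. The lamination is only assumed to be continuous, both along the leaves and across them. We also show that this fails in every even codimension greater than two.

It follows that no symplectic lamination of the complex projective plane has a diffuse invariant measure, whereas $\pr^4$ contains almost holomorphic laminations of middle dimension that have one.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a manifold. A lamination of codimension $c$ in $M$ is a closed subset that looks locally like the product of a ball with a closed subset of $\R^c$ (see Section \ref{sec:laminations}). Unless we say otherwise, codimensions are real. A foliated cycle $T$ is a transverse measure that is invariant under holonomy, and it is called diffuse when it has no atoms. Following Ruelle and Sullivan \cite{RS}, $T$ has a class $\{T\}\in H^c(M,\R)$, which is an average of the classes of the leaves.

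Two leaves picked independently according to a diffuse measure do not meet, so one expects that $\{T\}\smallsmile\{T\}=0$. Hurder and Mitsumatsu \cite{HM} proved this for transversally differentiable foliations. For holomorphic laminations that are transversally Lipschitz it was proved by Forn\ae ss and Sibony in $\pr^2$ \cite{FS}, and by Kaufmann in all compact K\"ahler manifolds \cite{K}. On complex surfaces the regularity of the lamination can be traded for a condition on the energy of the measure or on the potential of the current, see \cite{FS} and \cite{D1}. These hypotheses all serve to control the contribution of pairs of very close leaves. What happens without them has been asked even for holomorphic laminations of $\pr^2$, see \cite[Question 1.4]{D2}.

We determine the codimensions in which the vanishing holds for all laminations. In odd codimension it follows from the skew-symmetry of the cup product. Our main theorem deals with codimension two, where neither a complex structure nor any differentiability turns out to be needed.

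\begin{theorem}\label{thm:main}
Let $T$ be a diffuse foliated cycle directed by a topological lamination of codimension two in a manifold $M$. Then $\{T\}\smallsmile\{T\}=0$ in $H^4(M,\R)$.
\end{theorem}

The theorem covers $\mathcal C^0$ foliations, and $M$ need not be compact. In all the remaining codimensions the expectation is wrong.

\begin{theorem}\label{thm:counter}
For every even $c\geq 4$ there is a compact K\"ahler manifold of real dimension $2c$ containing a lamination of codimension $c$, with smooth leaves, that directs a diffuse foliated cycle $T$ with $\{T\}\smallsmile\{T\}\neq0$. The tangent spaces of the leaves can be made arbitrarily close to complex subspaces. For $c=4$ the manifold can be taken to be $\pr^4$.
\end{theorem}

Here is what the two theorems say about projective spaces. Other consequences are given in Section \ref{sec:applications}.

\begin{corollary}\label{cor:main}
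A lamination of $\pr^n$, $n\geq2$, by symplectic submanifolds of codimension two directs no diffuse foliated cycle. There is a lamination of $\pr^4$ by symplectic submanifolds of codimension four that directs one.
\end{corollary}

The first statement has content: Deroin \cite{De} constructed minimal symplectic solenoids in $\pr^2$. Its holomorphic case removes the Lipschitz hypothesis from \cite{K} in complex codimension one. The examples of Theorem \ref{thm:counter} are not holomorphic, and we prove nothing about holomorphic laminations of higher complex codimension.

The proof of Theorem \ref{thm:main} starts from a Bott-type vanishing argument. It gives a formal primitive of $\{T\}\smallsmile\{T\}$ made of integrals
\begin{equation}\label{eq:calabi}
\iint \Ang_h(x,y)\,\diff\mu(x)\,\diff\mu(y),
\end{equation}
where $\mu$ is the transverse measure, $h$ is a change of transverse coordinate and $\Ang_h(x,y)$ is the angle by which $h$ turns the vector $y-x$. For an area-preserving diffeomorphism this is Fathi's formula for the Calabi invariant, see \cite{GG1}. For a homeomorphism the integral may diverge. We renormalize it by replacing $\mu$ with a large finite set and adding a correction that depends on the braid traced by this set. The correction comes from the Burau representation at a parameter close to $1$, where the invariant Hermitian form has few negative directions.

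Two ideas are borrowed from surface dynamics. The use of braids and of the unitary Burau representation to produce quasimorphisms is due to Gambaudo and Ghys \cite{GG2,GG3}. The idea of approximating the Calabi invariant by quasimorphisms that ignore small supports and whose defects tend to zero is due to Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{C1,C2}, who carried it out for the area measure by means of Floer homology. Edtmair and Seyfaddini \cite{ES} built on such results to extend helicity to volume-preserving topological flows without rest points, which is a three-dimensional relative of Theorem \ref{thm:main}. The construction given here is elementary and applies to every diffuse measure.

Section \ref{sec:preliminaries} contains the definitions and a \v Cech description of $\{T\}$. The quasimorphism is built in Section \ref{sec:braids}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:counter} in Section \ref{sec:counter}. Section \ref{sec:applications} collects the applications.

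\section{Preliminaries}\label{sec:preliminaries}

\subsection{Laminations and foliated cycles}\label{sec:laminations}

Let $M$ be a smooth manifold and $\Lambda\subset M$ a closed set. A \emph{flow box} is an open set $U$ with a homeomorphism $(z,p):U\to B\times\R^c$, where $B$ is a Euclidean ball, such that $\Lambda\cap U=p^{-1}(K)$ for some closed set $K\subset\R^c$. The fibers of $p$ over $K$ are the \emph{plaques}.

A \emph{topological lamination} of codimension $c$ is a cover of $\Lambda$ by flow boxes such that, near each point of $\Lambda$ lying in two of them,
\begin{equation}\label{eq:transition}
p'=h(z,p),
\end{equation}
where each $h(z,\cdot)$ is an orientation-preserving embedding whose restriction to $K$ does not depend on $z$. In particular our laminations are transversally oriented. A \emph{foliated cycle} $T$ is given by a locally finite positive measure $\mu$ on each $K$, these measures being preserved by the maps $h(z,\cdot)$. If $M$ is oriented and the plaques form a continuous family of $\mathcal C^1$ graphs, we identify $T$ with the closed current obtained by averaging the plaques against $\mu$.

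\begin{example}\label{ex:laminations}
A closed union of leaves of a transversally oriented $\mathcal C^0$ foliation is a topological lamination. So is a transversally oriented lamination whose plaques extend locally to a foliation by a continuous family of $\mathcal C^1$ graphs, since a small smooth transversal meets each graph at most once. The local extensions need not agree with each other. This includes the embedded holomorphic laminations of \cite{K}. In a complex surface every family of disjoint holomorphic graphs has such an extension, by \cite{Sl}.
\end{example}

\subsection{The class of a foliated cycle}\label{sec:class}

Let $c=2$ and identify $\R^2$ with $\C$. We count angles in turns, so that $\arg$ takes values in $\R/\Z$. If $h$ is an orientation-preserving embedding of a closed topological disc $D\subset\C$ into $\C$, the function
$$\arg(h(y)-h(x))-\arg(y-x),\qquad x\neq y,$$
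has a continuous real lift $\Ang_h(x,y)$. It is symmetric in $x,y$ and unique up to an integer. A \emph{marked embedding} is such an $h$ with a choice of lift.

A real cohomology class is determined by its restrictions to neighborhoods of compact sets. We may therefore work near a fixed compact set, and we write as if $M$ were compact. Fix a Riemannian metric and finitely many flow boxes covering $\Lambda$. Let $\varepsilon>0$ be so small that each ball of radius $10\varepsilon$ meeting $\Lambda$ lies well inside one of the boxes, and that \eqref{eq:transition} holds, for any two such boxes, on a product of a ball and a disc containing it. Decreasing $\varepsilon$ makes these discs large enough for all the compositions used below. Inside such a ball we identify the plaques of the different boxes.

\begin{definition}
An \emph{angle system} consists of the following data.
\begin{enumerate}
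\item A finite cover of $M$ by geodesically convex balls $U_i$ of radius less than $\varepsilon$.
\item For each $i$, a Borel set $P_i$ of plaques passing within distance $\varepsilon$ of $U_i$, which contains all the plaques meeting some neighborhood of $\overline{U_i}$. If $P_i\neq\emptyset$ we choose a flow box around $U_i$, with transverse coordinate $p_i$. For a plaque $x$ and a point $m\in U_i$ not on $x$ we put
$$\phi_i(x,m)=\arg(p_i(m)-p_i(x))\ \text{ if } x\in P_i,\qquad \phi_i(x,m)=0\ \text{ otherwise.}$$
\item Real lifts $a_{ij}(x,m)$ of $\phi_j-\phi_i$, continuous in $m\in (U_i\cap U_j)\setminus x$, chosen as follows. For $x\in P_i\cap P_j$ we take $\Ang_{h(z(m),\cdot)}(p_i(x),p_i(m))$, where $h$ is the transition \eqref{eq:transition}, marked continuously in $z$. If $x$ is in exactly one of $P_i,P_j$, it stays away from the convex set $U_i\cap U_j$, and we take any lift that is bounded and Borel in $x$. In the other cases, and when $i=j$, we take $0$.
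\end{enumerate}
\end{definition}

We write $h_{ij}$ for the marked embedding $h(z,\cdot)$ at some fixed $z$. If $x\in P_i\cap P_j$ and $m$ lies on a plaque $y$, then
\begin{equation}\label{eq:aij}
a_{ij}(x,m)=\Ang_{h_{ij}}(p_i(x),p_i(y)).
\end{equation}
A plaque does not disconnect $U_i\cap U_j\cap U_l$, so the integer
$$w_{ijl}(x)=a_{jl}(x,m)-a_{il}(x,m)+a_{ij}(x,m)$$
does not depend on $m$. It is a bounded function of $x$, and for fixed $x$ it is the usual \v Cech cocycle dual to the plaque. The class $\{T\}$ is the class of the cocycle
$$c_{ijl}=\int w_{ijl}(x)\,\diff\mu(x).$$
It does not depend on the angle system, since any two systems are contained in a third one whose cover is the union of their covers.

\begin{remark}
When $T$ is a current this is its de Rham class, up to a sign convention. Indeed, write the plaques as graphs $\zeta=g_x(z)$ in smooth coordinates and replace $\phi_i$ with $\arg(\zeta-g_x(z))$. The difference has a continuous real lift, so $w$ is unchanged, and the new functions $a_{ij}$ are bounded. The currents $\eta_i=\int \diff\phi_i(x,\cdot)\,\diff\mu(x)$ satisfy $\diff\eta_i=T$ on $U_i$ and $\eta_j-\eta_i=\diff\int a_{ij}(x,\cdot)\,\diff\mu(x)$.
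\end{remark}

\subsection{Plane topology}

Besides the Schoenflies theorem and the Alexander trick we use two classical facts, see \cite[Sections 10 and 13]{M}.
\begin{enumerate}
\item[(P1)] A finite topological graph in $\C$ can be made polygonal by a homeomorphism that is arbitrarily close to the identity and is supported in a prescribed neighborhood of the graph.
\item[(P2)] A compact totally disconnected subset of $\C$ is covered by the interiors of finitely many disjoint closed topological discs of arbitrarily small diameter.
\end{enumerate}

\section{A quasimorphism on the braid groups}\label{sec:braids}

A real function $f$ on a group is a \emph{quasimorphism} if its \emph{defect} $\sup|f(gg')-f(g)-f(g')|$ is finite. Its homogenization $\lim f(g^n)/n$ is invariant under conjugation and has at most twice the defect of $f$, see \cite[Chapter 2]{Ca}.

\subsection{The rotation number}

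We recall a standard construction, cf.\ \cite{BG}. Let $V$ be a finite-dimensional complex vector space with a non-degenerate Hermitian form. Choose an orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative subspace and let $r=\dim V_-$. If $g\in U(V)$ has blocks $g_{\pm\pm}$, then $g_{--}$ is invertible, and $g_{--}^{-1}g_{-+}$ and $g_{+-}g_{--}^{-1}$ have norm less than $1$. Hence
$$(gg')_{--}=g_{--}(1+Y)g'_{--}\quad\text{with}\quad\|Y\|<1.$$
The pairs $(g,t)\in U(V)\times\R$ with $t\equiv\arg\det g_{--}$ form a central extension $\widetilde U(V)$ of $U(V)$ by $\Z$, with product
$$(g,t)(g',t')=\Big(gg',\ t+t'+\frac1{2\pi}\operatorname{Im}\operatorname{tr}\log(1+Y)\Big).$$
The eigenvalues of $1+Y$ have positive real part, so $t$ is a quasimorphism of defect at most $r/4$. Let $\rot$ be its homogenization. Since $U(V)$ acts transitively on the splittings, the pair $(\widetilde U(V),\rot)$ does not depend on the splitting. Choosing adapted splittings we get the following properties.
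\begin{enumerate}
\item[(R1)] The defect of $\rot$ is at most $r/2$. The lifts of a given $g$ are distinguished by their rotation numbers, which fill a coset of $\Z$.
\item[(R2)] On the preimage of the stabilizer of a maximal negative subspace $V_-$, the function $\rot$ is a homomorphism and $\rot\equiv\arg\det(g|_{V_-})$.
\item[(R3)] Orthogonal sum lifts to a homomorphism $\widetilde U(V)\times\widetilde U(V')\to\widetilde U(V\oplus V')$ under which rotation numbers add.
\end{enumerate}
What matters for us is that the defect does not depend on $\dim V_+$.

\subsection{The Burau representation}

Let $B_n$ be the braid group, $\sigma_1,\dots,\sigma_{n-1}$ its counterclockwise generators and $\Delta_n$ the half twist. We denote by $\wri:B_n\to\Z$ the exponent sum and by $\beta\oplus\beta'$ the juxtaposition of two braids.

\begin{proposition}\label{prop:A}
Let $0<\theta<1/4$ be irrational. There are homogeneous quasimorphisms $A_\theta:B_n\to\R$, $n\geq1$, such that
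\begin{enumerate}
\item the defect of $A_\theta$ on $B_n$ is at most $\theta n/2$,
\item $A_\theta=0$ on $B_n$ if $\theta n<1$,
\item $A_\theta(\beta\oplus\beta')=A_\theta(\beta)+A_\theta(\beta')$,
\item $A_\theta(\Delta_n^2)=\sum_{1\leq j<\theta n}(\theta n-j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V_n$ have basis $e_1,\dots,e_{n-1}$ and the Hermitian form given by $\langle e_s,e_s\rangle=2\cos\pi\theta$ and $\langle e_s,e_{s\pm1}\rangle=-1$, the other products being zero. The Gram matrix has eigenvalues $2\cos\pi\theta-2\cos(j\pi/n)$, $1\leq j<n$. So the form is non-degenerate and $r=\lfloor\theta n\rfloor$. With $q=e^{i\pi\theta}$, let $\sigma_s$ act by
$$v\longmapsto v-q\langle v,e_s\rangle e_s.$$
This map fixes $e_s^\perp$ and multiplies $e_s$ by $-q^2$, so it is unitary. The braid relations hold: this is the reduced Burau representation with Squier's form \cite{Sq}.

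Any two basis vectors span a positive subspace. Therefore the group generated by any two of the $\sigma_s$ fixes some maximal negative subspace pointwise. By (R2) its elements have unique lifts of rotation number zero, and these lifts form a group. Thus the lifts of the $\sigma_s$ with rotation number zero satisfy the braid relations and define a homomorphism $B_n\to\widetilde U(V_n)$. Let $A_\theta$ be its composition with $\rot$.

Properties (1) and (2) follow from (R1) and (R2). For (3), the space $V_{n+n'}$ is the orthogonal sum of $V_n$, $V_{n'}$ and a line on which $B_n\times B_{n'}$ acts trivially. The sum of the lifted representations agrees with the lifted representation of $B_{n+n'}$ on the generators of $B_n\times B_{n'}$, so (R3) applies.

To prove (4), let $\sigma_{\rm o}$ and $\sigma_{\rm e}$ be the products of the generators of odd and of even index. By (2) and (3), $A_\theta$ vanishes on both. The braid $\sigma_{\rm o}\sigma_{\rm e}$ is conjugate to $\sigma_1\cdots\sigma_{n-1}$, so its $n$-th power is $\Delta_n^2$. For $1\leq j<n/2$ put $\alpha=j\pi/n$ and
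$$u=\sum_{s\text{ odd}}\sin(s\alpha)\,e_s,\qquad v=\sum_{s\text{ even}}\sin(s\alpha)\,e_s.$$
The plane $\Pi_j$ spanned by $u$ and $v$ is the sum of the eigenlines of the Gram matrix with indices $j$ and $n-j$. These planes are mutually orthogonal and their orthogonal complement is positive. The plane $\Pi_j$ has signature $(1,1)$ if $j<\theta n$ and is positive otherwise. Up to a common positive factor we have $\langle u,u\rangle=\langle v,v\rangle=2\cos\pi\theta$ and $\langle u,v\rangle=-2\cos\alpha$. Moreover
$$\sigma_{\rm o}u=-q^2u,\quad\sigma_{\rm o}v=v+2q\cos\alpha\,u,\qquad\sigma_{\rm e}v=-q^2v,\quad\sigma_{\rm e}u=u+2q\cos\alpha\,v.$$
It follows that $\xi=u+q^{-1}e^{i\alpha}v$ satisfies, with the same factor,
$$\sigma_{\rm o}\sigma_{\rm e}\,\xi=q^2e^{-2i\alpha}\xi,\qquad\langle\xi,\xi\rangle=-4\sin\alpha\,\sin(\pi\theta-\alpha).$$

Let $j<\theta n$. On $\Pi_j$ each of $\sigma_{\rm o},\sigma_{\rm e}$ fixes a negative line pointwise, so it has a lift of rotation number zero. The rotation number of the product of these lifts lies in $[-1/2,1/2]$ by (R1). Since $\xi$ is negative, it is congruent to $\theta-j/n$ by (R2). Hence it equals $\theta-j/n$. By (R3) we get $A_\theta(\sigma_{\rm o}\sigma_{\rm e})=\sum_{j<\theta n}(\theta-j/n)$, and (4) follows by homogeneity.
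\end{proof}

We now put
$$G_\theta=2A_\theta-\theta^2\wri.$$
This is a homogeneous quasimorphism of defect at most $\theta n$ on $B_n$, and it is additive under juxtaposition. If $f$ is the fractional part of $\theta n$, then (4) and $\wri(\Delta_n^2)=n(n-1)$ give $G_\theta(\Delta_n^2)=f(1-f)-(1-\theta)\theta n$. The quadratic terms have cancelled:
\begin{equation}\label{eq:twist}
|G_\theta(\Delta_n^2)|\leq\theta n.
\end{equation}
The cancellation extends to \emph{permutation braids}, that is, to positive braids in which two strands cross at most once.

\begin{lemma}\label{lemma:permutation}
There is an absolute constant $C$ such that $|G_\theta(\beta)|\leq C(1+\theta n)^{5/3}$ for every permutation braid $\beta\in B_n$.
\end{lemma}

\begin{proof}
The permutation braid that exchanges two adjacent blocks of sizes $n',n''$ is $\Delta_{n'+n''}(\Delta_{n'}\oplus\Delta_{n''})^{-1}$, juxtaposed with trivial braids. By \eqref{eq:twist} the value of $G_\theta$ on it is $O(\theta n)$.

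Let $n_0=\lfloor1/\theta\rfloor$, and let $g_m$ be the maximum of $|G_\theta|$ on permutation braids with at most $3^mn_0$ strands. Proposition \ref{prop:A}(2) gives $g_0\leq1$. For $m\geq1$, divide the $n$ positions into three intervals of length at most $3^{m-1}n_0$. Sort the strands into nine classes according to the intervals in which they start and end. Then
$$\beta=(\beta_1\oplus\beta_2\oplus\beta_3)\,\gamma\,(\beta_4\oplus\beta_5\oplus\beta_6),$$
where all the factors are permutation braids and $\gamma$ permutes the nine classes as blocks. This is the reduced decomposition of a permutation through the shortest element of its double coset. The braid $\gamma$ is a product of at most $36$ exchanges of adjacent blocks. Hence $g_m\leq6g_{m-1}+O(3^m)$, and so $g_m=O(6^m)$. As $6<3^{5/3}$, the lemma follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first renormalize the integral \eqref{eq:calabi} for a single embedding. We then choose transverse coordinates in which the renormalized integrals can be added up, and assemble them into a cochain.

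\subsection{Local result}

Let $h:D\to\C$ be a marked embedding. It is the end of an isotopy that starts at the inclusion and along which each vector $y-x$ turns by $\Ang_h(x,y)$. Let $Q$ be a finite set in the interior of $D$. Following $Q$ along the isotopy, and ordering $Q$ and $h(Q)$ lexicographically by real and imaginary parts, we get a braid $\beta(h,Q)$. It does not depend on the isotopy, because a loop of embeddings produces a pure braid that commutes with all braids, that is, a power of the full twist. We have $\beta(h'h,Q)=\beta(h',h(Q))\,\beta(h,Q)$.

Let $\rho(x,y)\in(-1/4,1/4]$ be the angle of the line through $x$ and $y$, and let $R(Q)$ be the sum of $\rho$ over ordered pairs of distinct points of $Q$. Counting crossings gives
\begin{equation}\label{eq:writhe}
\sum_{x\neq y\in Q}\Ang_h(x,y)=\wri\beta(h,Q)+R(h(Q))-R(Q).
\end{equation}

From now on we consider sequences, indexed by $N\to\infty$, of integers $k$, irrational numbers $\theta\in(0,1/4)$ and finite sets $Q$ such that
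$$\theta k\to\infty\quad\text{and}\quad\#Q=O(k).$$
The index $N$ is omitted. The sets $Q$ stay in a compact subset of the interior of $D$. Embeddings do not depend on $N$ unless we say so. We define
$$\Gamma(h,Q)=\frac{G_\theta(\beta(h,Q))}{(\theta k)^2},\qquad S(h,Q)=\frac1{k^2}\sum_{x\neq y\in Q}\Ang_h(x,y)+\Gamma(h,Q).$$
The sum $S$ is our substitute for \eqref{eq:calabi}. It need not stay bounded as $N\to\infty$. The bound on the defect of $G_\theta$ gives
\begin{equation}\label{eq:cocycle}
\Gamma(h'h,Q)=\Gamma(h',h(Q))+\Gamma(h,Q)+o(1),
\end{equation}
and the same holds for $S$. Here $h$ and $h'$ are allowed to depend on $N$.

Two embeddings $h,h'$ of $D$ are \emph{equivalent relative to} a set $K\subset D$ if they are homotopic through continuous maps that agree with $h$ on $K$ and send $D\setminus K$ to $\C\setminus h(K)$.

\begin{lemma}\label{lemma:equivalent}
If the marked embeddings $h,h'$ are equivalent relative to $K$, then $\Ang_h-\Ang_{h'}$ is constant on pairs of points of $K$, and $\Gamma(h,Q)=\Gamma(h',Q)+o(1)$ for $Q\subset K$.
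\end{lemma}

\begin{proof}
For any finite $Q\subset K$ the two braids induce the same outer automorphism of the free group. By Artin's theorem \cite{A} they differ by a power of the full twist. The exponent is the value of $\Ang_h-\Ang_{h'}$ on every pair in $Q$, so it does not depend on $Q$. We conclude by \eqref{eq:twist}.
\end{proof}

A \emph{wall} is an orientation-preserving embedding $f:[-1,1]^2\to\C$. Its \emph{arc} is $f(\{0\}\times[-1,1])$. The two \emph{sides} of the square are $\{\operatorname{Re}\leq0\}$ and $\{\operatorname{Re}>0\}$, and their images are the sides of the wall.

\begin{lemma}\label{lemma:wall}
Let $f$ be a wall whose arc is polygonal, and let $Q^-,Q^+$ be the parts of $Q$ on the two sides of the square. Then
$$\Gamma(f,Q)=\Gamma(f,Q^-)+\Gamma(f,Q^+)+o(1).$$
Moreover $\Ang_f(x,y)$ is bounded for $x,y$ on opposite sides in a compact subset of the open square.
\end{lemma}

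\begin{proof}
Call a homeomorphism of $\C$ \emph{tame} if it is a finite composition of rotations and of homeomorphisms $(s,t)\mapsto(s,g(s,t))$ with $g$ increasing in $t$. A map of the second kind is joined to the identity by an isotopy that preserves the lexicographic order. So its braids are trivial and its angles are bounded. The braids of a rotation by a positive angle of less than a half turn are permutation braids. By Lemma \ref{lemma:permutation} and \eqref{eq:cocycle}, a tame map $g$ has bounded angles and satisfies $\Gamma(g,Q)=o(1)$.

Let $D$ be a slightly smaller concentric square containing the points under consideration. Extend the image of its vertical axis, outside $f(D)$, to a simple polygonal line $\ell$ that coincides with $i\R$ near infinity, with the same orientation. By the Schoenflies theorem $f|_D$ extends to a homeomorphism of $\C$ sending $i\R$ to $\ell$. The proof of the polygonal Schoenflies theorem \cite[Section 3]{M} carries $i\R$ to $\ell$ by finitely many pushes across triangles. Each push moves all points parallel to a fixed line, so it is tame.

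Hence $f=g\circ f_0$ on $D$, where $g$ is tame and $f_0$ preserves both half-planes. By the Alexander trick $f_0$ is isotopic to the identity through maps with the same property. By Lemma \ref{lemma:equivalent} we may use the marking given by this isotopy. Then $|\Ang_{f_0}|\leq1/2$ for points on opposite sides, and $\beta(f_0,Q)=\beta(f_0,Q^-)\oplus\beta(f_0,Q^+)$. The lemma follows from \eqref{eq:cocycle} and the additivity of $G_\theta$.
\end{proof}

The next lemma is the reason for adding $\Gamma$ to the sum of the angles.

\begin{lemma}\label{lemma:stable}
Suppose that $k^{-1}\sum_{x\in Q}\delta_x$ converges to a measure $\nu$ such that $\nu$ and $h_*\nu$ give no mass to vertical lines. Let $Q'$ be finite sets admitting bijections $Q\to Q'$ whose maximal displacement tends to $0$. Then there is a sequence $n_*=o(k)$, independent of $\theta$, such that
$$S(h,Q')=S(h,Q)+o(1)\quad\text{provided that}\quad\theta n_*<1.$$
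\end{lemma}

\begin{proof}
There are homeomorphisms $g=g_N$, supported in the interior of $D$ and converging uniformly to the identity, with $g(Q)=Q'$. Indeed, take orthonormal coordinates $(s,t)$ in which $t$ is injective on $Q$ and $s$ is injective on $Q'$. Let $\chi$ be a fixed smooth cut-off function equal to $1$ near these sets. We first correct the coordinate $s$ by a map $(s+\chi(s,t)u(t),t)$ and then the coordinate $t$ by a map $(s,t+\chi(s,t)v(s))$, with $u,v$ small and continuous.

The maps $g'=hgh^{-1}$, extended by the identity, also converge uniformly to the identity. We mark $g$ and $g'$ by compactly supported isotopies, so that $hg=g'h$ as marked embeddings. By \eqref{eq:cocycle} it is enough to show that $S(g,Q)$ and $S(g',h(Q))$ tend to $0$. The two cases are identical and we treat the first. By \eqref{eq:writhe},
$$S(g,Q)=\frac{2A_\theta(\beta(g,Q))}{(\theta k)^2}+\frac{R(Q')-R(Q)}{k^2}.$$
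The last term tends to $0$, because $\rho$ is bounded and is continuous outside a set of measure zero for $\nu\otimes\nu$.

For the first term we use a classical fragmentation, cf.\ \cite{LR}. Let $\delta\to0$ bound the displacement of $g$, and draw vertical lines at mutual distance $4\delta$. The image of each line stays within distance $\delta$ of it. By the Schoenflies theorem there is a homeomorphism $g_1$ that agrees with $g$ on these lines and is compactly supported in their open $2\delta$-neighborhoods. Write $g=g_1g_2$. Then $g_2$ fixes the lines and $g_1$ fixes the lines halfway between them.

By the Alexander trick, $\beta(g_2,Q)$ and $\beta(g_1,g_2(Q))$ are juxtapositions of braids, one for each strip of width $4\delta$. The number of strands of each of these is at most the largest number $n_*$ of points of $Q$ in a vertical strip of width $12\delta$. The hypothesis on $\nu$ gives $n_*=o(k)$. If $\theta n_*<1$, then $A_\theta$ vanishes on both factors by Proposition \ref{prop:A}. So $|A_\theta(\beta(g,Q))|\leq\theta\,\#Q$, and the first term is $O(1/\theta k)$.
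\end{proof}

\subsection{Choice of coordinates}

Let $T$ be as in Theorem \ref{thm:main} and fix an angle system $(U_i,P_i,p_i,a_{ij})$. In this subsection we only consider indices with $P_i\neq\emptyset$. In each transverse plane we write $K$ for the set that parametrizes the plaques.

The embeddings $h_{jl}\circ h_{ij}$ and $h_{il}$ are equivalent relative to $K$. Indeed, by \eqref{eq:transition} the second one has the form $t\mapsto h(z(t),h'(z',t))$, where $h'$ and $h$ are the transitions from $i$ to $j$ and from $j$ to $l$. It suffices to deform $z(t)$ and $z'$ to the constants used in the definition of $h_{jl}$ and $h_{ij}$.

\begin{lemma}\label{lemma:position}
For every $\delta>0$ there are finitely many walls for each index $l$, called $l$-walls, and orientation-preserving homeomorphisms $\psi_i$ of $\C$, with the following properties.
\begin{enumerate}
\item The closure of $p_l(P_l)$ lies in the interior of the image of each $l$-wall. The sides of the $l$-walls divide $p_l(P_l)$ into sets of diameter less than $\delta$.
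\item If $f$ is an $l$-wall and $U_i$ meets $U_l$, then $\psi_i\circ h_{li}\circ f$ is equivalent, relative to $f^{-1}(K)$, to a wall with polygonal arc.
\item In the coordinate $\psi_i\circ p_i$ the measure $\mu$ gives no mass to vertical lines.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $l$ take a small rectangle around $p_l(P_l)$ and a fine grid in it. Each segment of the grid is the arc of a wall whose image is the rectangle. Property (1) holds, and it persists if each wall is moved by a small homeomorphism. We move the walls one after the other, so that each new arc $\gamma$ satisfies the following conditions:
\begin{itemize}
\item $\gamma\cap\partial K$ is nowhere dense in $\gamma$;
\item $\gamma$ meets the earlier arcs in a finite set disjoint from $\partial K$.
\end{itemize}
If $\gamma$ has index $l$, the earlier arcs in question are those of the indices $l'$ with $U_{l'}$ within distance $2\varepsilon$ of $U_l$, transported by $h_{l'l}$. Let $E$ be their union.

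Call a point of $E$ regular if it is not in $\partial K$ and if near it $E$ coincides with the interior of one of these arcs. A point that is not regular is in $\partial K$, or is an endpoint, or lies on the boundary, inside one arc, of its intersection with another. So these points form a compact totally disconnected set. By (P2), a small homeomorphism moves this set off the segment $\gamma$. The image of $E$ is then a one-dimensional manifold near $\gamma$. By (P1), a second small homeomorphism makes it polygonal near $\gamma$, with no edge parallel to $\gamma$. All nearby parallel translates of $\gamma$ now meet the image of $E$ in finitely many points, which are images of regular points. The closed set $\partial K$ is nowhere dense, so by Baire's theorem a generic translate meets its image in a nowhere dense set. We pull back such a translate by the two homeomorphisms. This completes the inductive step.

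Now fix $i$ and consider the arcs of the walls $h_{li}\circ f$ appearing in (2). On $K$ the transitions compose exactly. So two of these arcs have finitely many common points in $K$, all in the interior of $K$. Their other common points form a compact subset of $\C\setminus K$. Using (P1), we move each arc by a small homeomorphism compactly supported in $\C\setminus K$, so that near this compact set the arcs are polygonal and in general position. Each wall is thereby replaced with an equivalent one, and the union of the arcs becomes a finite graph. By (P1) there is a homeomorphism $\psi_i$ that makes it polygonal.

Finally, a diffuse measure charges at most countably many lines. We obtain (3) by composing $\psi_i$ with a rotation.
\end{proof}

The subsets into which the $l$-walls divide $P_l$ will be called \emph{$l$-cells}.

\subsection{Global result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
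We keep the angle system above, with its cocycles $w$ and $c$. We will construct a second cocycle $c'$ representing $\{T\}$ and show that $c\smallsmile c'$ is a limit of coboundaries.

\smallskip
\noindent\emph{Step 1: a finer angle system.}
Cover $M$ by finitely many balls $V_b$ of a small radius $\eta$, such that each concentric ball $10V_b$ lies in some $U_{i(b)}$. For $x$ in exactly one of $P_i,P_j$, the functions $a_{ij}(x,\cdot)$ are equicontinuous. We take $\eta$ so small that they vary by less than $1$ on balls of radius $10\eta$. Together with \eqref{eq:aij}, this shows that on such a ball in $U_i\cap U_j$ every function $a_{ij}(x,\cdot)$ is constant along each plaque $y\neq x$. We denote its value by $a_{ij}(x,y)$.

Apply Lemma \ref{lemma:position} with a small $\delta$. Let $P'_b$ be the union of the $i(b)$-cells containing a plaque that meets $2V_b$. If $\delta$ is small, all the plaques in $P'_b$ meet $3V_b$. We complete $(V_b,P'_b,p_{i(b)})$ to an angle system. For $x\in P'_b\cap P'_{b'}$ we use the markings already chosen. For $x\in P'_b\setminus P'_{b'}$ the plaque $x$ avoids $2V_{b'}$, so for small $\delta$ we can choose lifts that vary by less than $1/10$ as $x$ moves in an $i(b)$-cell. We do the same with $b$ and $b'$ exchanged. Let $w'$ and $c'$ be the resulting cocycles.

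If $\delta$ is small, $w'_{b_0b_1b_2}$ is constant on each intersection of an $i(b_0)$-cell, an $i(b_1)$-cell and an $i(b_2)$-cell. When this set lies in all three $P'_{b_s}$, this follows from Lemma \ref{lemma:equivalent}. Otherwise its plaques stay at distance at least $\eta$ from $V_{b_0}\cap V_{b_1}\cap V_{b_2}$. By uniform continuity the three terms defining the integer $w'$ then vary by less than $1/10$ each.

We now replace $p_i$ with $\psi_i\circ p_i$ in the first system, leaving the second one as it is. This adds to $a_{ij}(x,m)$ the function
$$\mathbf 1_{P_j}(x)\Ang_{\psi_j}(p_j(x),p_j(m))-\mathbf 1_{P_i}(x)\Ang_{\psi_i}(p_i(x),p_i(m)).$$
So $w$ and $c$ do not change, and $a_{ij}(x,y)$ still makes sense. We keep the notation $p_i$, $h_{ij}$, $a_{ij}$ for the new objects.

Let $\sigma$ be a simplex of the nerve of $(V_b)$. A \emph{$\sigma$-cell} is a set of positive measure that is an intersection of one $i(b)$-cell for each vertex $b$ of $\sigma$, and is contained in $P'_b$ for some vertex $b$. The plaques in $P'_b$ meet $U_{i(b')}$ for every vertex $b'$. Hence each cell of a face of $\sigma$ is a union of $\sigma$-cells, up to a null set.

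\smallskip
\noindent\emph{Step 2: finite sets.}
Given $N$, divide the cells of every $3$-simplex into finitely many Borel pieces of diameter less than $1/N$. Do the same for every $4$-simplex, refining the partitions of its faces, and discard the pieces of measure zero. The measure of a piece of a face is the sum of the measures of the pieces of the $4$-simplex contained in it. This is a finite homogeneous linear system with integer coefficients. It therefore has a positive rational solution whose total distance from the given solution is less than $1/N$.

Let $k\geq N$ be a common denominator of this solution. In a piece with weight $n/k$ choose $n$ distinct plaques, which is possible because $\mu$ is diffuse. In this way every cell $A$ of a simplex of dimension $3$ or $4$ receives a finite set $Q_A\subset A$, and
$$\frac1k\sum_{x\in Q_A}\delta_x\longrightarrow\mu|_A.$$
Cells of different simplices are regarded as different. Suppose that a cell $A$ of a $3$-simplex is the union of the cells $A_1,\dots,A_r$ of a $4$-simplex containing it. Then $Q_A$ and $Q_{A_1}\cup\dots\cup Q_{A_r}$ have the same number of points in each piece of $A$. So they are related by a bijection whose displacement tends to $0$.

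By Lemma \ref{lemma:position}(3), Lemma \ref{lemma:stable} applies to these pairs of sets and to the maps $h_{ij}$. There are finitely many cases, and we let $n_*=o(k)$ be the largest of the corresponding sequences. We choose $\theta$ irrational between $1/(2n_*+8)$ and $1/(n_*+4)$. Then $\theta n_*<1$ and $\theta k\to\infty$.

\smallskip
\noindent\emph{Step 3: the renormalized integrals.}
Let $A$ be a cell of a simplex $\sigma$ of dimension $3$ or $4$, and let $i,j$ belong to the set $i(\sigma)$ of indices of its vertices. Put
$$J_{ij}(A)=S\big(h_{ij},p_i(Q_A)\big)+\int_{y\in A}\int_{x\notin A}a_{ij}(x,y)\,\diff\mu(x)\,\diff\mu(y).$$

Consider an $l$-wall $f$ with $l\in i(\sigma)$. Lemma \ref{lemma:position}(2) gives walls $f_i$ and $f_j$ with polygonal arcs in the planes of $p_i$ and $p_j$, and $h_{ij}\circ f_i$ is equivalent to $f_j$. By \eqref{eq:cocycle} and Lemmas \ref{lemma:equivalent} and \ref{lemma:wall} we obtain:
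\begin{itemize}
\item[$(*)$] $a_{ij}(x,y)$ is bounded for $y\in A$ and $x\in P_l$ on opposite sides of $f$, and $\Gamma(h_{ij},\cdot)$ is additive up to $o(1)$ when a finite subset of $A$ is divided by $f$.
\end{itemize}
If $x\notin A$ is close to $y\in A$, then some such wall separates them. For the other pairs $a_{ij}$ is bounded by continuity. So the integrand in $J_{ij}(A)$ is bounded.

We claim that, if $A$ is the union of $A_1,\dots,A_r$ as in Step 2, then
\begin{equation}\label{eq:additive}
J_{ij}(A)=\sum_sJ_{ij}(A_s)+o(1).
\end{equation}
Indeed, by Lemma \ref{lemma:stable} we may replace $Q_A$ with the union of the $Q_{A_s}$. Applying $(*)$ to one wall at a time we get
$$S\big(h_{ij},p_i(Q_A)\big)=\sum_sS\big(h_{ij},p_i(Q_{A_s})\big)+\frac1{k^2}\sum_{s\neq s'}\ \sum_{x\in Q_{A_s},\,y\in Q_{A_{s'}}}a_{ij}(x,y)+o(1).$$
In the last sum $a_{ij}$ is bounded. It is continuous off the diagonal, and the diagonal has measure zero because $\mu$ is diffuse. So this term converges to $\sum_{s\neq s'}\iint_{A_s\times A_{s'}}a_{ij}$, which proves \eqref{eq:additive}.

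Next, for $i,j,l\in i(\sigma)$ we have
\begin{equation}\label{eq:coboundary}
J_{jl}(A)-J_{il}(A)+J_{ij}(A)=c_{ijl}\,\mu(A)+o(1).
\end{equation}
Indeed, by \eqref{eq:cocycle} and Lemma \ref{lemma:equivalent} the terms $\Gamma$ contribute $o(1)$, and $w_{ijl}$ is equal to a constant $n$ on $A$. The sums of angles contribute $n\,\mu(A)^2+o(1)$. The integrals contribute $\mu(A)\int_{x\notin A}w_{ijl}\,\diff\mu$.

\smallskip
\noindent\emph{Step 4: the primitive.}
For a $3$-simplex $\sigma=(b_0,\dots,b_3)$ put
$$\Phi(\sigma)=\sum_{A\ \sigma\text{-cell}}J_{i(b_0)i(b_1)}(A)\,w'_{b_1b_2b_3}(A).$$
Let $\tau=(b_0,\dots,b_4)$ be a $4$-simplex, and abbreviate both $b_s$ and $i(b_s)$ to $s$. By \eqref{eq:additive}, the value of $\Phi$ on each face of $\tau$ can be computed with $\tau$-cells, up to $o(1)$. Hence the coboundary of $\Phi$ takes on $\tau$ the value
$$\sum_{A\ \tau\text{-cell}}\Big[(J_{12}-J_{02})\,w'_{234}+J_{01}\,(w'_{134}-w'_{124}+w'_{123})\Big](A)+o(1).$$
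Since $w'$ is a cocycle, $w'_{134}-w'_{124}+w'_{123}=w'_{234}$. By \eqref{eq:coboundary} the value is therefore
$$c_{012}\sum_A\mu(A)\,w'_{234}(A)+o(1)=c_{012}\,c'_{234}+o(1).$$
So the cocycle $c\smallsmile c'$, which represents $\{T\}\smallsmile\{T\}$, is a limit of coboundaries. The nerve is finite and does not depend on $N$, so the coboundaries form a closed subspace. Thus $c\smallsmile c'$ is a coboundary.
\end{proof}

\section{Counterexamples in higher codimension}\label{sec:counter}

We obtain Theorem \ref{thm:counter} by splitting a submanifold into more and more sheets. At each stage, every pair of new sheets stays together in one direction, and its intersections can be pushed away in that direction. The pattern of the splitting is suggested by the tree of lattices in $\F_2((t))^2$.

\begin{lemma}\label{lemma:tower}
There are $\F_2$-vector spaces $X_n$ of dimension $n\geq0$ and surjective linear maps $\pi_1,\pi_2,\pi_3:X_n\to X_{n-1}$ with the following property. For $n\geq2$, the map $\pi=\pi_i\circ\pi_i:X_n\to X_{n-2}$ does not depend on $i$, and the kernels of $\pi_1,\pi_2,\pi_3$ in $X_n$ are the three lines of the plane $\ker\pi$.
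\end{lemma}

\begin{proof}
Start with $X_0=0$ and $X_1=\F_2$. For $n\geq 2$, the space of triples $(y_1,y_2,y_3)\in X_{n-1}^3$ with $\pi_1y_1=\pi_2y_2=\pi_3y_3$ maps onto $X_{n-2}$ with kernel $\F_2^3$. Let $X_n$ be a hyperplane of this space that meets the kernel in the vectors with sum zero, and let $\pi_i$ be the $i$-th projection.
\end{proof}

\begin{proposition}\label{prop:solenoid}
Let $\Sigma$ be a closed oriented manifold of dimension $c\geq3$. Suppose that it is the union of two connected compact domains $\Sigma_0,\Sigma_1$ meeting along their common boundary, and that this boundary is a disjoint union of three non-empty closed hypersurfaces $Y_1,Y_2,Y_3$. Let $E\to\Sigma$ be an oriented vector bundle of rank $c$. Then $E$ contains a compact lamination that directs a diffuse foliated cycle homologous to the zero section. Its plaques are graphs of smooth local sections, which vary continuously in the $\mathcal C^\infty$ topology and can be taken arbitrarily $\mathcal C^1$-small.
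\end{proposition}

\begin{proof}
Write $\Sigma_n$ for $\Sigma_0$ or $\Sigma_1$ according to the parity of $n$. Fix a metric on $E$ and disjoint closed tubular neighborhoods $C_i$ of the $Y_i$. For $n\geq1$ and $x\in X_n$ we construct smooth sections $v^i_x$ over $C_i$ and $u_x$ over $\Sigma_n$ such that
\begin{enumerate}
\item if $x\neq x'$ and $\pi_ix=\pi_ix'$, then $v^i_{x'}=-v^i_x$ and this section has no zeros;
\item if $n\geq2$, then $u_x=v^i_{\pi_ix}+v^i_x$ on $C_i\cap\Sigma_n$, and $|v^i_x|<\frac12|v^i_{\pi_ix}|$;
\item if $n\geq2$, $x\neq x'$ and $\pi x=\pi x'$, then $u_x-u_{x'}$ has no zeros.
\end{enumerate}
The union of $\Sigma_1$ and the $C_i$ is connected and has non-empty boundary, so $E$ has a section $v$ without zeros there. For $n=1$ we take $u_x=v^i_x=\pm v$, with opposite signs for the two elements of $X_1$.

Let $n\geq2$ and consider the four elements of a fiber of $\pi:X_n\to X_{n-2}$. Since $\dim Y_i<c$, we can choose small sections $v^i_x$ as in (1). Then (2) defines four disjoint sections over the sets $C_i\cap\Sigma_n$, and we want to extend them disjointly to $\Sigma_n$. As $c\geq3$, the space of ordered configurations of four points in $\R^c$ is $(c-2)$-connected. Its homotopy group in degree $c-1$ is $\Z^6$, detected by the directions of the six differences, see \cite{FN}. So the only obstructions are the relative Euler numbers of the six differences $u_x-u_{x'}$ over $\Sigma_n$.

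By Lemma \ref{lemma:tower}, for each pair $\{x,x'\}$ there is an $i$ with $\pi_ix=\pi_ix'$. Over $C_i$ the difference is then $2v^i_x$. By modifying $v^i_x=-v^i_{x'}$ over a ball of $Y_i$ we can give the Euler number of this pair any value. By the inequality in (2), this does not affect the other five numbers. So all six can be made zero, and the induction continues.

Let $\lambda_1>\lambda_2>\cdots$ be positive numbers. Let $\chi_i$ be a cut-off function supported in $C_i$ and equal to $1$ near $Y_i$. For $x\in X_n$ define a section over $\Sigma_n$ by $s_x=\lambda_1u_x$ if $n=1$, and by
$$s_x=\lambda_{n-1}u_x-(\lambda_{n-1}-\lambda_n)\sum_i\chi_iv^i_x\quad\text{if } n\geq2.$$
For $n\geq 2$ we have $s_x=\lambda_{n-1}v^i_{\pi_ix}+\lambda_nv^i_x$ near $Y_i$. There are constants $\kappa_n,M_n>0$, independent of the $\lambda$'s, such that $\|s_x\|_{\mathcal C^n}\leq M_n\lambda_{n-1}$ for $n\geq2$, and $|s_x-s_{x'}|\geq\kappa_n\lambda_n$ for the pairs in (3) and for the pair in $X_1$.

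Let $K_0$ and $K_1$ be the inverse limits under $\pi$ of the $X_n$ with $n$ even and with $n$ odd. For $\xi=(\xi_n)\in K_0$ put $s_\xi=s_{\xi_2}+s_{\xi_4}+\cdots$ over $\Sigma_0$. For $\xi\in K_1$ put $s_\xi=s_{\xi_1}+s_{\xi_3}+\cdots$ over $\Sigma_1$. We let the $\lambda_n$ be small and decrease fast. Then these series converge in $\mathcal C^\infty$ and are $\mathcal C^1$-small. Moreover, in each fiber the balls of radius $\kappa_n\lambda_n/3$ around the partial sums ending at the index $n$ are disjoint, and each contains in its interior the four balls that follow it. In particular the graphs of the $s_\xi$ are disjoint.

For each $i$, the relations $\xi_{n-1}=\pi_i\xi_n$ define an isomorphism of compact groups $K_0\simeq K_1$. Near $Y_i$, two corresponding sections are both equal to $\sum_{n\geq1}\lambda_nv^i_{\xi_n}$. So the graphs glue along the $Y_i$. To get a flow box over a small ball of $\Sigma$, we straighten the nested balls by isotopy extension in the fibers, one generation at a time. The composition converges to a fiber-preserving homeomorphism because the radii tend to $0$.

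The Haar probability measures of $K_0$ and $K_1$ are diffuse and are preserved by the gluings. They define a foliated cycle, and contracting the fibers of $E$ deforms it to the zero section.
\end{proof}

\begin{remark}
For $c=2$ the extension step breaks down: the fundamental group of the configuration space is a pure braid group, and a braid is not determined by its linking numbers. Theorem \ref{thm:main} shows that this cannot be circumvented.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\Sigma=Z\times\pr^{c/2-1}$, where $Z$ is a curve of genus two. Cutting $Z$ into two pairs of pants along three non-separating circles gives the required decomposition of $\Sigma$. Apply Proposition \ref{prop:solenoid} to a tubular neighborhood of the diagonal of $\Sigma\times\Sigma$. The leaves are $\mathcal C^1$-close to a complex submanifold, and the self-intersection of $T$ is the Euler characteristic $\chi(\Sigma)=-c$.

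For the last statement, let $W\subset\pr^4$ be the intersection of a quadric cone of rank four with a general quadric. Projection from the vertex gives a double cover $(\varphi,\varphi'):W\to\pr^1\times\pr^1$, and the fibers of $\varphi$ are conics. The normal bundle $N_W$ is the sum of two copies of $\varphi^*\mathcal O(2)\otimes\varphi'^*\mathcal O(2)$. Two sections of $\varphi'^*\mathcal O(2)$ without common zeros embed $\varphi^*\mathcal O(2)$ as a subbundle of $N_W$.

Let $Z$ be the curve $\zeta^3=P$ in the total space of $\mathcal O(2)\to\pr^1$, where $P$ is a section of $\mathcal O(6)$ vanishing at six distinct regular values of $\varphi$. It has genus four. The surface $\Sigma=Z\times_{\pr^1}W$ is a complex submanifold of $\varphi^*\mathcal O(2)\subset N_W$, and it maps to $Z$ with connected fibers. Three circles of regular values that cut $Z$ into two tori with three holes give the required decomposition of $\Sigma$.

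Contract $\Sigma$ towards the zero section of $N_W$ and send it into $\pr^4$ by the normal exponential map. The differential of this map is $\C$-linear along the zero section. We get a submanifold of $\pr^4$ homologous to $3W$ whose tangent spaces are as close as we wish to complex subspaces. Proposition \ref{prop:solenoid}, applied to its normal bundle, gives a foliated cycle with self-intersection $12^2$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Laminations of four-manifolds}

If $T$ and $T'$ are diffuse foliated cycles directed by the same lamination of codimension two, Theorem \ref{thm:main} applied to $T$, $T'$ and $T+T'$ gives $\{T\}\smallsmile\{T'\}=0$. In dimension four this has the following consequence.

\begin{corollary}
Consider a topological lamination by surfaces in a closed oriented four-manifold. The classes of its diffuse foliated cycles span an isotropic subspace for the intersection form, of dimension at most $\min(b_2^+,b_2^-)$. If the intersection form is definite, all these classes are zero.
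\end{corollary}

\subsection{Symplectic laminations}

A lamination in a symplectic manifold is called \emph{symplectic} if its plaques are symplectic submanifolds, with the induced orientation, that vary continuously in the $\mathcal C^1$ topology. Laminations that are holomorphic for a tame almost complex structure are examples.

\begin{corollary}\label{cor:symplectic}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq4$ with $b_2(M)=1$. A symplectic lamination of codimension two in $M$ directs no non-zero diffuse foliated cycle. If it has no compact leaf, it has no non-zero invariant transverse measure.
\end{corollary}

\begin{proof}
A non-zero foliated cycle $T$ satisfies $\langle T,\omega^{n-1}\rangle>0$. So $\{T\}$ is a non-zero multiple of $\{\omega\}$ and its square is not zero. By Theorem \ref{thm:main} the measure has an atom. The leaf of an atom meets each compact transversal in a finite set, and is therefore compact.
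\end{proof}

This gives the first part of Corollary \ref{cor:main}. The second part follows from Theorem \ref{thm:counter}, because a subspace close to a complex subspace is symplectic.

\subsection{Holomorphic laminations with singularities}

Since Theorem \ref{thm:main} does not require compactness, it also applies when the lamination has a small singular set.

\begin{corollary}
Let $X$ be a compact complex manifold and $Z\subset X$ an analytic subset, empty or of complex codimension at least three. Let $T$ be a positive closed $(1,1)$-current on $X$. Suppose that on $X\setminus Z$ it is a diffuse foliated cycle directed by a lamination by complex hypersurfaces. Then $\{T\}\smallsmile\{T\}=0$ in $H^4(X,\R)$. In particular, if $X=\pr^n$ with $n\geq2$, then $T=0$.
\end{corollary}

\begin{proof}
If $n=\dim_\C X$, duality gives $H^4(X,X\setminus Z)\simeq H_{2n-4}(Z)=0$. So the restriction $H^4(X,\R)\to H^4(X\setminus Z,\R)$ is injective, and we apply Theorem \ref{thm:main} on $X\setminus Z$.
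\end{proof}

In view of Example \ref{ex:laminations}, the case $X=\pr^2$ says that there is no non-zero diffuse closed uniformly laminar current on the projective plane. This is the answer expected in \cite[Question 1.4]{D2}.

\begin{thebibliography}{99}

\bibitem{A} E. Artin, \emph{Theory of braids}, Ann. of Math. 48 (1947).

\bibitem{BG} J. Barge and \'E. Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. 294 (1992).

\bibitem{Ca} D. Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem{C1} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi 10 (2022).

\bibitem{C2} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces}, arXiv:2206.10749.

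\bibitem{De} B. Deroin, \emph{Surfaces branch\'ees et sol\'eno\"{\i}des $\varepsilon$-holomorphes}, arXiv:math/0411593.

\bibitem{D1} R. Dujardin, \emph{Sur l'intersection des courants laminaires}, Publ. Mat. 48 (2004).

\bibitem{D2} R. Dujardin, \emph{Geometric methods in holomorphic dynamics}, arXiv:2109.04185.

\bibitem{ES} O. Edtmair and S. Seyfaddini, \emph{A universal extension of helicity to topological flows}, preprint, 2025.

\bibitem{FN} E. Fadell and L. Neuwirth, \emph{Configuration spaces}, Math. Scand. 10 (1962).

\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{Harmonic currents of finite energy and laminations}, Geom. Funct. Anal. 15 (2005).

\bibitem{GG1} J.-M. Gambaudo and \'E. Ghys, \emph{Enlacements asymptotiques}, Topology 36 (1997).

\bibitem{GG2} J.-M. Gambaudo and \'E. Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004).

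\bibitem{GG3} J.-M. Gambaudo and \'E. Ghys, \emph{Braids and signatures}, Bull. Soc. Math. France 133 (2005).

\bibitem{HM} S. Hurder and Y. Mitsumatsu, \emph{The intersection product of transverse invariant measures}, Indiana Univ. Math. J. 40 (1991).

\bibitem{K} L. Kaufmann, \emph{Self-intersection of foliated cycles on complex manifolds}, arXiv:1602.07238.

\bibitem{LR} F. Le Roux, \emph{Simplicity of $\mathrm{Homeo}(\mathbb D^2,\partial\mathbb D^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms}, J. Symplectic Geom. 8 (2010).

\bibitem{M} E. E. Moise, \emph{Geometric topology in dimensions 2 and 3}, Graduate Texts in Mathematics 47, Springer, 1977.

\bibitem{RS} D. Ruelle and D. Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology 14 (1975).

\bibitem{Sl} Z. S\l odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991).

\bibitem{Sq} C. C. Squier, \emph{The Burau representation is unitary}, Proc. Amer. Math. Soc. 90 (1984).

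\end{thebibliography}

\end{document}
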